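\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathrm R}}
\def\WW{{\mathrm W}}
\def\Rc{{\mathrm{Rc}}}
\def\SS{{\mathrm S}}
\def\KK{{\mathrm K}}
\def\cA{{\mathcal A}}
\def\id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Four-manifolds of $1/10$-Pinched Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented four-manifold with $\frac1{10}\le \KK\le 1$ is homeomorphic to the sphere or the complex projective plane. The best previous constant was $\frac{1}{1+3\sqrt3}\approx0.161$. The same conclusion holds under pointwise $\frac17$-pinching, and when the sectional curvature is at least $\frac1{28}$ of the scalar curvature. We also extend the definiteness theorem of Cao and Tran: their eigenvalue condition is needed only on average, and their constant $\frac56$ can be raised to $\frac67$. Under each of these conditions, a metric with harmonic Weyl tensor is half conformally flat.
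\end{abstract}
\maketitle

\section{Introduction}
Pinching problems ask how far the curvature of a manifold may vary before new topology appears. In dimension four, the first test case is $\mathbb S^2\times\mathbb S^2$. H. Hopf asked whether it carries a metric of positive sectional curvature $\KK$, and such a metric was recently constructed by S. Brendle and P.K. Hung \cite{BH}. Positivity alone is therefore no obstruction, and the question becomes quantitative.

\begin{prob}
For which $\delta>0$ must a closed oriented four-manifold with $\delta\le\KK\le1$ be homeomorphic to $\mathbb S^4$ or $\mathbb{CP}^2$?
\end{prob}

The values $\frac4{19}$, $0.188$ and $0.171$ were obtained by M. Ville, W. Seaman and K. Ko, respectively; see \cite{BKM} for this history. The best value known to us is $\frac1{1+3\sqrt3}\approx 0.161$. It is due to R. Bettiol, M. Kummer and R. Mendes \cite{BKM} and rests on a definiteness theorem of R. Di\'ogenes and E. Ribeiro \cite{DR}. A related problem of S.T. Yau compares $\KK$ with the scalar curvature $\SS$. There the threshold for the sphere is $\KK>\frac{\SS}{24}$, by E. Costa and E. Ribeiro \cite{CR}; see \cite{LMP} for higher dimensions.

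X. Cao and H. Tran \cite{CT} treated both kinds of pinching through the biorthogonal curvature $\KK^\perp$, the mean of the sectional curvatures of a plane and its orthogonal complement. Let $\lambda_1$ be the first positive eigenvalue of the Laplacian on functions. Their main theorem says that the intersection form is definite, meaning $b_+b_-=0$, if $\SS>0$ and
\begin{equation}\label{CT}
\KK^\perp\le\frac{\SS(2\SS+9\lambda_1)}{12(\SS+3\lambda_1)}.
\end{equation}
The other three hypotheses in that theorem each imply \eqref{CT}. One of them is $\Rc\ge k>0$ with $\KK^\perp\le\frac56k$, and another was found independently in \cite{DRR}.

Our main result is the following. Manifolds are connected, and the subscripts $\min$ and $\max$ refer to the planes at a single point.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed oriented four-manifold with $\SS>0$. Assume one of the following:
\begin{enumerate}
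\item $\KK^\perp<\frac{\SS+3\lambda_1}{6}$ and
\[\int_M\frac{\SS(2\SS+9\lambda_1)-12(\SS+3\lambda_1)\KK^\perp_{\max}}{(\SS+6\lambda_1)(\SS+3\lambda_1-6\KK^\perp_{\max})}\,dv\ge0;\]
\item $\Rc\ge k$ and $\KK^\perp\le\frac67k$ for a constant $k>0$;
\item $\KK\ge\frac{\SS}{28}$ at each point;
\item $\KK_{\min}\ge\frac17\KK_{\max}$ at each point;
\item $\frac1{10}\le\KK\le1$.
\end{enumerate}
Then $M$ is definite. In cases $(3)$, $(4)$ and $(5)$, $M$ is homeomorphic to $\mathbb S^4$ or $\mathbb{CP}^2$.
\end{theorem}

\begin{remark}
Under \eqref{CT}, the first inequality in $(1)$ holds and the integrand is nonnegative everywhere. Hence Theorem \ref{main} contains \cite[Theorem 1.1]{CT}.
\end{remark}

\begin{remark}
Part $(5)$ is the principal new statement. Together with Lichnerowicz's estimate, \eqref{CT} gives definiteness at $\delta=\frac1{10}$ for Einstein metrics, but only at $\delta=\frac1{1+3\sqrt3}$ for general metrics. Parts $(3)$ and $(4)$ go below the thresholds $\frac1{24}$ and $\frac14$ with no assumption on $\lambda_1$ and no global normalization. We do not claim that our constants are optimal.
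\end{remark}

\begin{coro}\label{sums}
Neither $\mathbb S^2\times\mathbb S^2$ nor $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ has a metric as in Theorem \ref{main}. Also, $\mathbb{CP}^2\#\mathbb{CP}^2$ has no metric satisfying $(3)$, $(4)$ or $(5)$.
\end{coro}

The same proof extends \cite[Theorem 1.2]{CT}.

\begin{theorem}\label{weyl}
If $(M,g)$ is as in Theorem \ref{main} and its Weyl tensor is harmonic, then $\WW^+\equiv0$ or $\WW^-\equiv0$.
\end{theorem}

We do not pursue Einstein metrics, for which a classification under $\KK\ge0$ has been announced in \cite{OAI}.

Let us outline the argument. As in \cite{CT}, we start from Bochner formulas and refined Kato inequalities. They reduce definiteness to the positivity of one of two Schr\"odinger operators $-\Delta+P_\pm$. For part $(5)$, the key observation is that the Ricci curvature is large wherever one of the potentials is small. A uniform bound on $\lambda_1$ loses this information. We keep it by using B. Klartag's needle decomposition \cite{Kl}, and we solve the resulting one-dimensional problem with an explicit Lyapunov function. Part $(1)$ refines the use of the Poincar\'e inequality in \cite{CT}, and part $(2)$ replaces it by symmetrization. Parts $(3)$ and $(4)$ follow M. Gursky's conformal method \cite{Gu}; compare \cite{CGZ}. Finally, the homeomorphism type is determined, as in \cite{BKM}, by the inequality $\chi>2|\tau|$, which we extend to $\frac1{10}$-pinching.

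Section \ref{prelim} contains background and the algebraic estimates. Section \ref{global} treats global pinching, and Section \ref{other} treats conditions $(1)$--$(4)$. The proofs are completed in Section \ref{class}.

\section{Preliminaries}\label{prelim}
Throughout, $(M,g)$ is a closed oriented four-manifold, and $\overline f$ is the mean value of a function $f$.

\subsection{\textbf{Curvature Decomposition}}
On $\wedge^+\oplus\wedge^-$, the curvature operator has the form
\[\RR=\begin{pmatrix}\frac{\SS}{12}\id+\WW^+&B\\B^T&\frac{\SS}{12}\id+\WW^-\end{pmatrix}.\]
We use Hilbert--Schmidt norms for the blocks. Oriented planes correspond to bivectors $\xi=\frac{\alpha+\beta}{\sqrt2}$ with unit $\alpha\in\wedge^+$ and $\beta\in\wedge^-$. Let $\mu_\pm\ge0$ be the largest eigenvalue of $\WW^\pm$. Then $\mu_\pm^2\le\frac23|\WW^\pm|^2$ and $\KK^\perp_{\max}=\frac{\SS}{12}+\frac{\mu_++\mu_-}2$. Define
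\[P_\pm=\frac{\SS}6-\mu_\pm,\qquad L_\pm=-\Delta+P_\pm.\]
It follows that
\begin{equation}\label{Prange}
P_++P_-=\frac{\SS}2-2\KK^\perp_{\max},\qquad \frac{\SS}3-2\KK^\perp_{\max}\le P_\pm\le\frac{\SS}6.
\end{equation}
We call a Schr\"odinger operator \emph{positive} if its lowest eigenvalue is positive.

The Finsler--Thorpe trick (see \cite[Section 2]{BKM}) says that an algebraic curvature operator in dimension four has $\KK\ge0$ if and only if adding some multiple of the Hodge star makes it positive semidefinite. So, at a point where $\KK\ge1$, there is a number $\theta$ with
\[\cA:=\RR-\id+\theta\,*=\begin{pmatrix}A&B\\B^T&C\end{pmatrix}\ge0.\]
Writing a circle for the trace-free part, we have
\begin{equation}\label{dict}
\SS=12+2\tr\cA,\quad \WW^+=\mathring A,\quad \WW^-=\mathring C,\quad \KK(\xi)=1+\cA(\xi,\xi).
\end{equation}

\subsection{\textbf{Topology and Harmonic Forms}}
The Euler characteristic and the signature are given by \cite{Besse}
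\begin{equation}\label{GB}
\begin{aligned}
8\pi^2\chi&=\int_M\Big(|\WW^+|^2+|\WW^-|^2+\frac{\SS^2}{24}-2|B|^2\Big),\\
12\pi^2\tau&=\int_M\big(|\WW^+|^2-|\WW^-|^2\big).
\end{aligned}
\end{equation}
The next lemma is standard; see \cite{Gu,GL}.

\begin{lemma}\label{vanish}
If $L_+$ is positive, then $b_+=0$. If also $\WW^+$ is divergence free, then $\WW^+\equiv0$. The same holds with the signs reversed.
\end{lemma}
\begin{proof}
Let $\phi$ be a harmonic self-dual form and $m=2$, or let $\phi=\WW^+$ be divergence free and $m=3$. Then
\[\Delta|\phi|^2\ge2|\nabla\phi|^2+2mP_+|\phi|^2,\qquad|\nabla\phi|^2\ge\big(2-\tfrac1m\big)|\nabla|\phi||^2.\]
These are the Bochner formulas and refined Kato inequalities of \cite{Se,De,GL}, combined with $36\det\WW^+\le6\mu_+|\WW^+|^2$ from \cite[Lemma 2.2]{CT}. Put $N=|\phi|^2+\epsilon$ and $u=N^{1/(2m)}$. Then $\Delta u\ge P_+u|\phi|^2/N$, so
\[\int_M\big(|\nabla u|^2+P_+u^2\big)\le\epsilon\int_MP_+N^{\frac1m-1}=O(\epsilon^{1/m}).\]
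Letting $\epsilon\to0$ gives $\phi\equiv0$.
\end{proof}

\subsection{\textbf{Needle Decomposition}}
We need Klartag's theorem with a variable Ricci bound. A version for metric measure spaces is \cite[Theorem 3.6]{CNR}.

\begin{lemma}\label{needle}
Let $\rho,f$ be continuous functions with $\Rc\ge\rho$ and $\overline f=0$. Then $M$ is the disjoint union of a set $Z$, on which $f=0$ almost everywhere, and a family of open minimizing geodesic segments, called needles. The volume measure on $M\setminus Z$ disintegrates into measures on the needles. For almost every needle, this measure is finite and has the form $J\,dt$, where $t$ is arclength and $J$ is smooth and positive. Moreover,
\[\int fJ\,dt=0,\qquad y'\ge\frac{y^2}3+\rho\quad\text{for } y=-\frac{J'}J.\]
\end{lemma}
\begin{proof}
For constant $\rho$, this is \cite[Theorems 1.4 and 1.5]{Kl}. The needles are the interiors of the transport rays of a $1$-Lipschitz function $\varphi$. The disintegration and the differential inequality hold, by \cite[Theorem 1.4]{Kl}, for every $1$-Lipschitz function on every geodesically convex manifold.

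Apply the latter statement to $\varphi|_U$, where $U$ runs through a countable base of strongly convex balls. The needles of $\varphi|_U$ are the intersections of the original needles with $U$. By uniqueness of disintegration, their measures are almost surely multiples of $J\,dt$. Thus, on almost every needle and for all $U$, we have $y'\ge y^2/3+\inf_U\rho$ inside $U$. Shrinking $U$ proves the claim.
\end{proof}

\subsection{\textbf{Basic Estimates}}
The first estimate links the potentials to the Ricci curvature.

\begin{lemma}\label{link}
If $1\le\KK\le10$, there is a continuous function $s:M\to[-1,1]$ such that
\[P_\pm\ge2\mp6s,\qquad\Rc\ge3+9s^2.\]
\end{lemma}
\begin{proof}
Let $a,c$ be the largest eigenvalues of $A,C$. By \eqref{dict},
\[P_+=2+\tfrac23\tr A+\tfrac13\tr C-a,\qquad P_++P_-=4+\tr\cA-a-c\ge4.\]
Set $6s=(2-P_+)_+-(2-P_-)_+$. At most one of the two terms is nonzero, so $P_\pm\ge2\mp6s$.

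For the remaining bounds we may assume, by symmetry, that $s>0$ at the given point. Let $\alpha$ be a unit eigenvector for $a$, and let $v$ be any unit tangent vector. The map $e\mapsto\sqrt2(v\wedge e)^+$ is an isometry from $v^\perp$ onto $\wedge^+$. Hence some plane through $v$ has the form $\xi=\frac{\alpha+\beta}{\sqrt2}$. By the Cauchy--Schwarz inequality for $\cA$ and the bound $\cA(*\xi,*\xi)\le9$,
\[6s=2-P_+\le\tfrac13\big(a-C(\beta,\beta)\big)=\tfrac23\cA(\xi,*\xi)\le2\sqrt{\KK(\xi)-1}.\]
Therefore $9s^2\le\KK(\xi)-1\le\min\{9,\Rc(v,v)-3\}$.
\end{proof}

\begin{lemma}\label{seven}
At a point where $1\le\KK\le7$,
\[|\WW^+|^2+|\WW^-|^2+4|B|^2\le\frac{\SS^2}{12},\]
and equality implies $P_\pm\ge2$.
\end{lemma}
\begin{proof}
The Finsler--Thorpe trick for $7\,\id-\RR$ gives $0\le\cA\le\Lambda:=6\,\id+\theta'*$ for some $\theta'$. So $\cA$ is a convex combination of operators $\Lambda^{1/2}\Pi\Lambda^{1/2}$, with $\Pi$ an orthogonal projection. Through \eqref{dict}, both $P_\pm$ and
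\[\SS/\sqrt{12}-\big(|\WW^+|^2+|\WW^-|^2+4|B|^2\big)^{1/2}\]
are concave functions of $\cA$. It thus suffices to prove both claims for $\cA=\Lambda^{1/2}\Pi\Lambda^{1/2}$.

The space $\wedge^2$ splits orthogonally into lines and planes invariant under both $\Pi$ and $*$. Hence, in suitable orthonormal bases, $A,B,C$ are diagonal with entries $a_i,b_i,c_i$, where $b_1\ge b_2\ge b_3\ge0$. Put $t_i=a_i+c_i$. From $0\le\cA\le\Lambda$ we get $b_i^2\le a_ic_i$ and $2b_i\le t_i\le12-2b_i$. In particular, $b_i\le3$ and $t_i(12-t_i)\ge4b_i(6-b_i)$. The difference of the two sides in the lemma is
\begin{align*}
12&+\sum_i\Big(\tfrac13t_i(12-t_i)+\tfrac43a_ic_i-4b_i^2\Big)+\tfrac23\sum_{i<j}(t_it_j+a_ia_j+c_ic_j)\\
&\ge12+\sum_i(8b_i-4b_i^2)+4\sum_{i<j}b_ib_j\\
&\ge4(3-b_1)(1+b_1)+8(b_2+b_3)\ge0.
\end{align*}
Equality forces $a_1=b_1=c_1=3$ and $t_2=t_3=0$, and then $P_\pm=2$.
\end{proof}

The last estimate controls the integrand of $\chi-2\tau$.

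\begin{lemma}\label{sign}
At a point where $1\le\KK\le10$,
\[I:=\frac{\SS^2}{24}+\frac73|\WW^-|^2-\frac13|\WW^+|^2-2|B|^2>0.\]
\end{lemma}
\begin{proof}
Let $a_1\ge a_2\ge a_3$ be the eigenvalues of $A$, with orthonormal eigenvectors $\alpha_i$, and put $b_i=|B^T\alpha_i|$. Since $\cA\ge0$, we can write $B=A^{1/2}TC^{1/2}$ for a contraction $T$. The ordered eigenvalues of $TCT^T$ are at most those of $C$, so $TCT^T\le OCO^T$ for an isometry $O:\wedge^-\to\wedge^+$. The diagonal entries $c_i$ of $C$ in the basis $O^T\alpha_i$ therefore satisfy $b_i^2\le a_ic_i$.

Write $a,b,c$ for $a_1,b_1,c_1$. Let $\mathbf a,\mathbf c\in\mathbb R^3$ be the vectors $(a_i),(c_i)$ with their means subtracted. Then
\begin{equation}\label{I}
I\ge\tfrac16(6+\tr\cA)^2+\tfrac73|\mathbf c|^2-\tfrac13|\mathbf a|^2-2(b^2+a_2c_2+a_3c_3).
\end{equation}
If $a=0$, this is positive, so assume $a>0$. Choose a unit $\beta$ with $\langle\alpha_1,B\beta\rangle=b$. Then $C(\beta,\beta)\ge b^2/a$, and $\KK\le10$ gives
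\begin{equation}\label{ab}
a+2b+b^2/a\le18.
\end{equation}
In particular, $a\le18$ and $b\le\frac92$.

\emph{Case 1: $11c\ge18+3a$.} The right side of \eqref{I} equals
\[4\tr A+\tfrac16(6+\tr C-\tr A)^2+\tfrac73\big|\mathbf c-\tfrac37\mathbf a\big|^2-\tfrac{16}{21}|\mathbf a|^2+2(ac-b^2).\]
As $|\mathbf a|^2\le\frac23a^2$, we obtain $I\ge4a-\frac{32}{63}a^2+2(ac-b^2)$. This is positive if $a<\frac{63}8$. Otherwise it is at least $\frac{80}{11}a-\frac{81}2>0$.

\emph{Case 2: $11c<18+3a$.} Write $a_{2,3}=p\pm\epsilon$ and $c_{2,3}=q\pm\eta$, and put
\[\Phi=\tfrac16(6+a+c)^2+\tfrac{14}9c^2-\tfrac29a^2-2b^2.\]
The right side of \eqref{I} equals
\begin{multline*}
\Phi+p\big(4+\tfrac{10}9a+\tfrac23c\big)+\tfrac29q(18+3a-11c)\\
+\big(\tfrac49p^2-\tfrac83pq+\tfrac{20}9q^2\big)+\big(\tfrac{14}3\eta^2-4\epsilon\eta-\tfrac23\epsilon^2\big).
\end{multline*}
The last two brackets are at least $-\frac{16}{45}p^2\ge-\frac{16}{45}ap$ and $-\frac{32}{21}\epsilon^2\ge-\frac{16}{21}ap$, respectively. Hence $I\ge\Phi+p(4-\frac2{315}a)\ge\Phi$.

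Since $\Phi$ increases with $c\ge0$, we may replace $c$ by $b^2/a$. With $\Sigma=a+c$ and $D=a-c$, we then have
\[\Phi=6+\big(2-\tfrac89D\big)\Sigma+\tfrac56D^2,\]
which is positive for $D\le\frac94$. From \eqref{ab} and $4b^2=\Sigma^2-D^2$ we get $\Sigma\le9+D^2/36$. So, for $\frac94<D\le18$,
\[\Phi\ge\tfrac83+\tfrac2{81}(D-6)^2(24-D)>0.\qedhere\]
\end{proof}

\section{Global Pinching}\label{global}
In this section we show that, in the situation of Lemma \ref{link}, one of the operators $-\Delta+2\mp6s$ is positive. We begin in dimension one. Define the odd increasing function
\[\psi(s)=218s+69s^3.\]

\begin{prop}\label{oneD}
On a compact interval, let $J>0$ be smooth and let $s$ be continuous with values in $[-1,1]$. Suppose that $y=-J'/J$ satisfies
\begin{equation}\label{ric}
y'\ge\frac{y^2}3+3+9s^2.
\end{equation}
If $\int\big(u'^2+(2-6s)u^2\big)J\le0$ for some nonzero $C^1$ function $u$, then $\int\psi(s)J\ge\frac15\int J$.
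\end{prop}

The proof uses two polynomial inequalities. Let
\[F(w)=\frac{61w+7w^2}{40}.\]

\begin{lemma}\label{barrier}
For $w>0$ and $\sigma\ge0$, with $F$ and $F'$ evaluated at $w$,
\[\mathcal B:=F\cdot(12\sigma-2-9w+F)+2F'\cdot\big[(2-3w)(\sigma-w)+(1-\sigma)(2-\sigma)F\big]>0.\]
\end{lemma}
\begin{proof}
Expanding gives $1600\mathcal B=2wq_2\sigma^2-2q_1\sigma+wq_0$, where
\begin{align*}
q_2&=3721+1281w+98w^2,\\
q_1&=-4880+2723w+3843w^2+294w^3,\\
q_0&=244-1275w+2086w^2+49w^3.
\end{align*}
Here $q_0>0$, because $1275^2<4\cdot244\cdot2086$. For $w\le\frac45$ we have $q_1<0$, and the claim follows. For $w=\frac45+r$ with $r\ge0$, it suffices to show that $2w^2q_2q_0>q_1^2$. The coefficients of $1,r,\dots,r^7$ in $10^{-6}(2w^2q_2q_0-q_1^2)$ are, to three decimals,
\[3.587,\ \ 25.065,\ \ {-29.115},\ \ {-14.728},\ \ 13.206,\ \ 5.479,\ \ 0.502,\ \ 0.010.\]
So twice this polynomial is at least
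\begin{multline*}
6+50r-60r^2-30r^3+26r^4+10r^5+r^6\\
=3+(r-1)^2(3+56r+49r^2+12r^3+r^4),
\end{multline*}
which is positive.
\end{proof}

\begin{lemma}\label{lyap}
For $s,\zeta\in[-1,1]$ and $0\le x\le F(1-\zeta)$,
\begin{align*}
H:={}&108-72s+69s^3-208s\zeta+(104+18s)\zeta^2-12\zeta^3\\
&+x\big[-45-20s+34s^2+(10-4s-4s^2)\zeta+\zeta^2\big]\ge\tfrac15.
\end{align*}
\end{lemma}
\begin{proof}
As $H$ is affine in $x$, we only check the two endpoints. For $x=0$ we have $\partial_\zeta H=(208-36\zeta)(\zeta-s)$. The minimum is thus at $\zeta=s$, where $H=(1-s^2)(104-75s)+4+3s\ge1$.

For $x=F(1-\zeta)=1.7-1.875\zeta+0.175\zeta^2$, we have $H=h(\zeta)+0.175\zeta^4$. Here $h(\zeta)=\sum_{i=0}^3h_i\zeta^i$ has the exact coefficients
\begin{align*}
h_0&=31.5-106s+57.8s^2+69s^3,&h_2&=79.075+22s+13.45s^2,\\
h_1&=101.375-177.3s-70.55s^2,&h_3&=-12.125-0.7s-0.7s^2.
\end{align*}
We expand about a point $\zeta_0\in[-1,1]$ chosen below:
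\[h(\zeta)=h(\zeta_0)+h'(\zeta_0)(\zeta-\zeta_0)+\big(h_2+h_3(2\zeta_0+\zeta)\big)(\zeta-\zeta_0)^2.\]
If $\zeta_0\le0$, the last coefficient is at least $h_2+h_3>55$. If $s\ge\frac12$, it is at least $h_2+3h_3>55$. In either case,
\begin{equation}\label{taylor}
h(\zeta)\ge h(\zeta_0)-\frac{d^2}{220}\quad\text{whenever}\quad h'(\zeta_0)(\zeta-\zeta_0)\ge-d|\zeta-\zeta_0|.
\end{equation}
Below, $r\in[0,1]$. Coefficients are rounded to three decimals. This changes each polynomial by less than $0.003$, and the stated bounds allow for it.

(i) For $s=-\frac{1+r}2$, take $\zeta_0=-1$. Then $\zeta\ge\zeta_0$ and
\begin{align*}
h(\zeta_0)&=1.325-1.625r+9.75r^2-8.625r^3\\
&\ge1.325-1.625r+1.125r^2>0.7,\\
h'(\zeta_0)&\approx-6.338+61.925r-24.888r^2\ge-7.
\end{align*}

(ii) For $|s|\le\frac12$, take $\zeta_0=s-\frac12$. Then
\begin{align*}
h(\zeta_0)&\approx(2.097-6.038s^2+13.8s^4)+(1.444s-4.6s^3-0.7s^5),\\
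h'(\zeta_0)&\approx13.206-5.3s-74.8s^2+26.9s^3-2.1s^4\in[-14,14].
\end{align*}
The first bracket exceeds $1.43$, and the second has absolute value below $0.32$. So $h(\zeta_0)>1.1$.

(iii) For $s=\frac{1+r}2$, take $\zeta_0=\frac34r$. Then
\begin{align*}
h(\zeta_0)&\approx1.575-1.909r-0.060r^2+0.030r^3+1.596r^4-0.074r^5\\
&\ge1.57-2r+1.5r^4>0.5,\\
h'(\zeta_0)&\approx-4.913+16.231r-12.397r^2+3.863r^3-0.295r^4\in[-5,5].
\end{align*}

Now \eqref{taylor}, with $d=7,14,5$ respectively, gives $h(\zeta)>\frac15$.
\end{proof}

\begin{proof}(\textbf{of Proposition \ref{oneD}})
\emph{Step 1: a planar system.} Replace $s$ by $\min\{s,\theta\}$, where $\theta\in[0,1]$. This preserves \eqref{ric} and does not increase $\psi(s)$. The lowest Neumann eigenvalue of the quadratic form is positive for $\theta=0$ and nonpositive for $\theta=1$. By continuity, we may assume that it is zero. Then there is a positive $C^2$ solution of $(Ju')'=(2-6s)Ju$ with $u'=0$ at both endpoints. Put
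\[X=\frac{u'}u,\qquad x=X^2,\qquad\zeta=\frac{2yX-3X^2+3}9.\]
Then $X'=2-6s-x+yX$ and $9X\zeta'=2xy'+(2yX-6x)X'$. Substituting $yX=\frac32(3\zeta-1+x)$ and using \eqref{ric}, we find
\begin{equation}\label{system}
\begin{aligned}
Xx'&=x(1+9\zeta-12s+x),\\
X\zeta'&\ge2(3\zeta-1)(\zeta-s)+2s(1+s)x.
\end{aligned}
\end{equation}

\emph{Step 2: we have $|\zeta|\le1$ and $x\le F(1-\zeta)$.} Where $X=0$, this holds because $(x,\zeta)=(0,\frac13)$. Consider a component of $\{X\ne0\}$. The function $X$ vanishes at both of its ends. Reversing the parameter does not change $x$ or $\zeta$, so we may assume that $X>0$ on it.

Let $w=1-\zeta$, and let $G$ be the inverse of $F:[0,\infty)\to[0,\infty)$. The function $w-G(x)$ equals $\frac23$ at the right end. Suppose it has a zero, and take the last one. There $w>0$ and $x=F(w)$. By \eqref{system} and Lemma \ref{barrier} with $\sigma=1-s$,
\[X\big(x-F(w)\big)'\ge\mathcal B>0.\]
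So $w-G(x)$ is negative just after its last zero, which is impossible. Hence $\zeta\le1$ and $x\le F(1-\zeta)$.

Next, wherever $-1.1<\zeta<-1$, we have $x\le F(2.1)<4$, and \eqref{system} gives
\[X\zeta'>8(1+s)-2(1+s)x\ge0.\]
Since $\zeta=\frac13$ at the left end, it never drops below $-1$.

\emph{Step 3: the Lyapunov function.} Let $\ell=54+17\zeta-\zeta^2+3x$. Since $17-2\zeta>0$, the system \eqref{system} yields
\[\frac{(JX\ell)'}J=(2-6s-x)\ell+(17-2\zeta)X\zeta'+3Xx'\ge H-\psi(s).\]
By Step 2 and Lemma \ref{lyap}, $H\ge\frac15$. As $JX\ell$ vanishes at both endpoints, multiplying by $J$ and integrating finishes the proof.
\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{variable}
Let $s:M\to[-1,1]$ be continuous, and suppose that $\Rc\ge3+9s^2$. Then one of the operators $-\Delta+2\mp6s$ is positive.
\end{theorem}
\begin{proof}
Since $\psi$ is odd, after changing the sign of $s$ we may assume that $\overline{\psi(s)}\le0$. Let $u>0$ be a lowest eigenfunction of $-\Delta+2-6s$. It is of class $C^1$, and we must show that
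\begin{equation}\label{goal}
\int_M\big(|\nabla u|^2+(2-6s)u^2\big)>0.
\end{equation}
Apply Lemma \ref{needle} with $\rho=3+9s^2$ and $f=\psi(s)-\overline{\psi(s)}$. Almost everywhere on $Z$ we have $s\le0$, so the integrand is positive there. On almost every needle, \eqref{ric} holds and $\int\psi(s)J\le0$. We claim that
\[E(s):=\int\big(u'^2+(2-6s)u^2\big)J>0\]
on each such needle.

If $s\ge0$ along the needle, then $s\equiv0$ on it and the claim is clear. Otherwise, suppose that $E(s)\le0$, and let $\tilde s=\max\{s,(1-\epsilon)s\}$ for a small $\epsilon>0$. Then $\tilde s$ satisfies \eqref{ric}, $E(\tilde s)<0$, and $\int\psi(\tilde s)J<\frac15\int J$. Both strict inequalities persist on a large compact subinterval. This contradicts Proposition \ref{oneD}.

Since $|u'|\le|\nabla u|$, integrating over the needles gives \eqref{goal}.
\end{proof}

\section{Eigenvalue, Ricci, and Pointwise Conditions}\label{other}
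Here we show that each of conditions $(1)$--$(4)$ in Theorem \ref{main} makes $L_+$ or $L_-$ positive.

\begin{prop}\label{p1}
Under condition $(1)$, one of $L_\pm$ is positive.
\end{prop}
\begin{proof}
By \eqref{Prange}, the functions $f_\pm=\lambda_1/(\lambda_1+P_\pm)$ are positive, and strict convexity gives
\[f_++f_-\le\frac{6\lambda_1}{\SS+6\lambda_1}+\frac{3\lambda_1}{\SS+3\lambda_1-6\KK^\perp_{\max}},\]
with equality only if $\max\{P_+,P_-\}=\SS/6$. The integrand in $(1)$ is $2$ minus the right side. So $\overline{f_+}+\overline{f_-}\le2$.

Suppose that neither operator is positive, and let $u_\pm>0$ be lowest eigenfunctions with mean $1$. By the Poincar\'e and Cauchy--Schwarz inequalities,
\[0\ge\overline{|\nabla u_\pm|^2+P_\pm u_\pm^2}\ge\lambda_1\Big(\overline{u_\pm^2/f_\pm}-1\Big)\ge\lambda_1\Big(1/\overline{f_\pm}-1\Big).\]
Thus $\overline{f_\pm}=1$ and equality holds throughout. It follows that $u_\pm=f_\pm$, that $\phi_\pm=u_\pm-1$ solve $-\Delta\phi_\pm=\lambda_1\phi_\pm$, and that $\min\{\phi_+,\phi_-\}<0$ everywhere.

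Since $\overline{\phi_-}=0$, the function $\phi_+$ is not identically zero. Let $\Omega$ be a component of $\{\phi_+>0\}$. On its closure, $\phi_-<0$. The quotient $q=\phi_+/\phi_-$ solves $\mathrm{div}(\phi_-^2\nabla q)=0$, is negative in $\Omega$, and vanishes on $\partial\Omega\neq\emptyset$. This contradicts the maximum principle.
\end{proof}

\begin{prop}\label{p2}
Under condition $(2)$, one of $L_\pm$ is positive.
\end{prop}
\begin{proof}
Scale so that $k=3$. Then $\SS\ge12$, and \eqref{Prange} gives $P_++P_-\ge\frac67$ and $P_\pm\ge-\frac87$. Put $Q_+=\min\{P_+,2\}$ and $Q_-=\frac67-Q_+$. Then $Q_\pm\le P_\pm$ and $-\frac87\le Q_\pm\le2$. One of these two functions, call it $Q$, has mean at least $\frac37$.

Let $z$ be a height function on the unit sphere $\mathbb S^4$. Set $Q^*=-\frac87$ for $z>0$ and $Q^*=2$ for $z\le0$. For a positive $C^1$ function $u$ on $M$, let $u^*$ be its rearrangement on $\mathbb S^4$, increasing in $z$, with respect to the normalized volumes. By the L\'evy--Gromov inequality, $\overline{|\nabla u|^2}\ge\overline{|\nabla u^*|^2}$; see \cite{BM}. Also, $0\le2-Q\le\frac{22}7$ and $\overline{2-Q}\le\frac{11}7$, so the bathtub principle gives $\overline{(2-Q)u^2}\le\overline{(2-Q^*)(u^*)^2}$. It therefore suffices to show that $-\Delta+Q^*$ is positive on $\mathbb S^4$.

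On functions of $z$, we have $\Delta=(1-z^2)\partial_z^2-4z\partial_z$. The equation $\Delta U=-\frac87U$ has, on $z\ge0$, the solution
\[U=1-\sum_{n\ge1}\frac{e_n}{n+1}(1-z)^n,\qquad e_1=\frac47,\qquad\frac{e_{n+1}}{e_n}=\frac{n(n+3)-\frac87}{2(n+1)^2}.\]
These ratios lie in $(0,0.54)$, and $e_2=\frac{10}{49}$, $e_3=\frac{310}{3087}$. Hence
\[\sum e_n\le\frac47+\frac{10}{49}+\frac{310}{3087\cdot0.46}<0.995.\]
So $U>0$ on $[0,1]$, and $\kappa:=U(0)-U'(0)=1-\sum e_n>0$.

Extend $U$ to $z<0$ by $U(0)/(1-z)$, which solves $\Delta U=2U$. Then $(-\Delta+Q^*)U$ is $\kappa$ times the area measure of the equator. For every nonzero $f\in H^1(\mathbb S^4)$, it follows that
\[\int_{\mathbb S^4}\big(|\nabla f|^2+Q^*f^2\big)=\int_{\mathbb S^4}U^2\Big|\nabla\frac fU\Big|^2+\kappa\int_{\{z=0\}}\frac{f^2}U>0.\qedhere\]
\end{proof}

\begin{prop}\label{p34}
Under condition $(3)$ or $(4)$, one of $L_\pm$ is positive.
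\end{prop}
\begin{proof}
Let $Y>0$ be the Yamabe constant, so that $Y\|u\|_4^2\le\int_M(6|\nabla u|^2+\SS u^2)$. By \eqref{GB}, the integral $\int_M(\SS^2-48|B|^2)$ is conformally invariant. Evaluating it at a Yamabe metric shows that it is at most $Y^2$, an observation due to Gursky.

Suppose that neither operator is positive, and let $u_\pm$ be lowest eigenfunctions. For any $j\ge6$,
\[Y\|u_\pm\|_4^2\le\int_M(\SS-jP_\pm)u_\pm^2\le\|(\SS-jP_\pm)_+\|_2\,\|u_\pm\|_4^2.\]
Consequently,
\begin{equation}\label{conf}
\int_M\Big((\SS-jP_+)_+^2+(\SS-jP_-)_+^2+96|B|^2-2\SS^2\Big)\ge0.
\end{equation}
The integrand is homogeneous in the curvature, so we may rescale at each point to determine its sign.

Under $(3)$, take $j=14$ and normalize $\SS=28$. Then $\KK\ge1$ and $\tr\cA=8$. The integrand is convex on $\{\cA\ge0,\ \tr\cA=8\}$, so it attains its maximum at an operator of rank one. For such an operator, put $a=\tr A$ and $c=\tr C$. Then $|B|^2=ac$ and $P_\pm=2\mp\frac{a-c}3$. The integrand is
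\[\tfrac{196}9(a-c)^2+96ac-1568\le24(a+c)^2-1568=-32,\]
which contradicts \eqref{conf}.

Under $(4)$, take $j=6$. Since $(\SS-6P_\pm)^2=36\mu_\pm^2\le24|\WW^\pm|^2$, Lemma \ref{seven} shows that the integrand is nonpositive. So equality holds in that lemma at every point. Then $P_\pm>0$ on $M$, and both operators are positive, a contradiction.
\end{proof}

\section{The Classification}\label{class}
It remains to combine the preceding results.

\begin{proof}(\textbf{of Theorem \ref{main}})
In each case, $L_+$ or $L_-$ is positive. For $(1)$--$(4)$, this is the content of Propositions \ref{p1}, \ref{p2} and \ref{p34}. For $(5)$, rescale so that $1\le\KK\le10$, and apply Lemma \ref{link} and Theorem \ref{variable}. By Lemma \ref{vanish}, $M$ is definite.

Now assume $(3)$, $(4)$ or $(5)$. At each point, a positive multiple of the curvature tensor satisfies $1\le\KK\le10$. In case $(3)$, this is because $\cA\ge0$ and $\tr\cA=8$ imply $\KK\le9$. Orient $M$ so that $b_-=0$. By Synge's theorem, $M$ is simply connected, so $\chi=2+b_2$ and $\tau=b_2$. From \eqref{GB} and Lemma \ref{sign},
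\[8\pi^2(2-b_2)=8\pi^2(\chi-2\tau)=\int_MI>0.\]
Thus $b_2\le1$. By Freedman's theorem \cite{Fr}, a closed, simply connected, smooth four-manifold with $b_2\le1$ is homeomorphic to $\mathbb S^4$ or $\mathbb{CP}^2$.
\end{proof}

\begin{proof}(\textbf{of Corollary \ref{sums}})
The first two manifolds are indefinite, and the third has $b_2=2$.
\end{proof}

\begin{proof}(\textbf{of Theorem \ref{weyl}})
Both $\WW^+$ and $\WW^-$ are divergence free, and one of $L_\pm$ is positive. Lemma \ref{vanish} gives the conclusion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} P. B\'erard and D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{Besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{BKM} R. Bettiol, M. Kummer and R. Mendes, \emph{Geography of pinched four-manifolds}, arXiv:2106.02138.
\bibitem{BH} S. Brendle and P.K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
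\bibitem{CT} X. Cao and H. Tran, \emph{Four-manifolds of pinched sectional curvature}, Pacific J. Math. (2022); arXiv:1809.05158, whose numbering we follow.
\bibitem{CNR} E. Caputo, F. Nobili and T. Rossi, \emph{Comparison estimates on nonsmooth spaces with integrable Ricci lower bounds via localization}, arXiv:2509.22514.
\bibitem{CGZ} S.-Y. A. Chang, M. Gursky and S. Zhang, \emph{A conformally invariant gap theorem characterizing $\mathbb{CP}^2$ via the Ricci flow}, Math. Z. 294 (2020).
\bibitem{CR} E. Costa and E. Ribeiro Jr., \emph{Four-dimensional compact manifolds with nonnegative biorthogonal curvature}, Michigan Math. J. 63 (2014).
\bibitem{De} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).
\bibitem{DR} R. Di\'ogenes and E. Ribeiro Jr., \emph{Four-dimensional manifolds with pinched positive sectional curvature}, Geom. Dedicata 200 (2019).
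\bibitem{DRR} R. Di\'ogenes, E. Ribeiro Jr. and E. Rufino, \emph{Four-manifolds with positive curvature}, arXiv:1809.06150.
\bibitem{Fr} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{Gu} M. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000).
\bibitem{GL} M. Gursky and C. LeBrun, \emph{On Einstein manifolds of positive sectional curvature}, Ann. Global Anal. Geom. 17 (1999).
\bibitem{Kl} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. 249 (2017), no. 1180; arXiv:1408.6322, whose numbering we follow.
\bibitem{LMP} X. Li, E. Matinpour and P. Petersen, \emph{Yau's pinching problem and vanishing of Betti numbers}, arXiv:2611.27950.
\bibitem{OAI} OpenAI, \emph{Positively curved Einstein four-manifolds} and \emph{Zero-plane rigidity for Einstein four-manifolds}, preprints (2026), github.com/openai/math.
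\bibitem{Se} W. Seaman, \emph{Harmonic two-forms in four dimensions}, Proc. Amer. Math. Soc. 112 (1991).
\end{thebibliography}

\end{document}
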